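\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,lmodern}
\usepackage[margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{propintro}[theointro]{Proposition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{remintro}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Of}{\mathscr{O}}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Exp}{\mathsf{Exp}}
\newcommand{\Int}{\mathsf{Int}}
\newcommand{\Mul}{\mathsf{Mul}}
\newcommand{\Sm}{\mathsf{Small}}
\newcommand{\An}{\mathsf{An}}
\newcommand{\Pell}{\mathsf{Pell}}

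\title{Hilbert's tenth problem for non-archimedean\\ analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a rigid analytic space over a closed subfield of $\C_p$, and let $z$ be an analytic function on $X$ which is not locally constant. We show that no algorithm decides whether a system of polynomial equations over $\Z[z]$ has a solution in $\Of(X)$. This covers the open and the closed disc, and all affinoid and Stein spaces of positive dimension. The case of the affine line is a theorem of Lipshitz and Pheidas. The proof turns a solution of a Pell equation into an invertible function on an annulus of variable length, and reads a product of two integers on its valuation. It works over any non-archimedean field. We also show that Hilbert's tenth problem is unsolvable for the field of meromorphic functions on a closed polydisc.
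\end{abstract}

\tableofcontents

\section*{Introduction}

Let $p$ be a prime and let $k$ be a closed subfield of $\C_p$. This article is about polynomial equations whose unknowns are analytic functions on a rigid space $X$ over $k$. Given a ring $R$ and an element $z\in R$, \emph{Hilbert's tenth problem for $R$ with coefficients in $\Z[z]$} asks for an algorithm which decides whether a finite system of polynomial equations over $\Z[z]$ has a solution in $R$. We show that there is no such algorithm for $R=\Of(X)$ as soon as $z$ is not locally constant.

For $R=\Z$ the problem is unsolvable by the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}. Denef \cite{De78,De79} deduced the same for polynomial rings. Lipshitz and Pheidas \cite{LP} extended his method to $p$-adic entire functions, and Garcia-Fritz and Pasten \cite{GP} treated entire functions in positive characteristic. For meromorphic functions on the affine line, Vidaux \cite{Vi} proved undecidability when conditions of vanishing at the origin are allowed as well as equations. We refer to \cite{PZ} for a survey. In the other direction, the problem is solvable for germs of analytic functions at a point of $\C_p$, by Artin approximation \cite{Ar} and the theorem of Ax and Kochen \cite{AK}. Discs lie between these two cases. To our knowledge, the published results do not decide the question for the open or the closed disc over $\C_p$.

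Here is the main result.

\begin{theointro}\label{A}
Let $X$ be a rigid space over a closed subfield $k$ of $\C_p$. Let $z\in\Of(X)$ be a function which is not locally constant on $X(\C_p)$, and let $R$ be a ring with $\Q[z]\subset R\subset\Of(X)$. Then Hilbert's tenth problem for $R$ with coefficients in $\Z[z]$ is unsolvable.
\end{theointro}

The theorem applies to the analytic, the bounded and the overconvergent functions on a disc, and to $\Z_p[[z]][1/p]$. It also applies to every affinoid or Stein space of positive dimension, for instance to the Drinfeld spaces and their coverings. A version over an arbitrary non-archimedean field is given in Corollary \ref{general}.

To explain the difficulty we recall Denef's method. Write $z=W+W^{-1}$. The Pell equation
\[x^2+zxy+y^2=1\]
says that $x+yW$ has norm $1$. Its polynomial solutions are given by $x+yW=\pm W^n$, and for these $y(2)=\pm n$. This gives a Diophantine description of $\Z$. Lipshitz and Pheidas use the fact that there are no further entire solutions. On the closed unit disc there are many. For every constant $\varepsilon$ with $|\varepsilon|<1$, the function $(1+\varepsilon W)/(1+\varepsilon W^{-1})$ gives a solution with $y(2)=2\varepsilon/(1+\varepsilon)$. The values $y(2)$ now fill a neighbourhood of $\Z_p$, and they no longer single out the integers.

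A solution still has a discrete invariant. It is an invertible function of $W$ on an annulus, so its valuation is an affine function of $v(W)$ with an integral slope $n$. We record this slope instead of the value $y(2)$. Over an interval of length $1$ the valuation changes by $n$, and over an interval of length $m$ it changes by $mn$. Making the length of the annulus one of the unknowns, we obtain multiplication. The outcome is the following statement, in which the same equations are solved in a very small ring and in a very large one.

\begin{propintro}[Theorem \ref{main}]\label{B}
To each $P\in\Z[N_1,\dots,N_r]$ one can effectively attach a system $\Sigma_P$ over $\Z[z]$ with the following properties. If $P$ has a zero in $\Z^r$, then $\Sigma_P$ has a solution in $\Q[z]$. Otherwise $\Sigma_P$ has no solution in the Tate algebra $\C_p\langle z\rangle$.
\end{propintro}

\begin{remintro}\leavevmode
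\begin{itemize}
\item The supremum of the radii of convergence of the solutions of $\Sigma_P$ in $\C_p[[z]]$ is infinite in the first case and at most $1$ in the second. So this supremum cannot be computed from the equations, even approximately.
\item Pell equations with a variable coefficient are a classical tool in the subject, and they occur in \cite{De79}. The idea of representing an integer by the valuation of a function is also classical, see Pheidas \cite{Ph}, who uses the order at a point. We use the valuation of the ground field, whose value group is divisible, and integrality comes from the slope.
\end{itemize}
\end{remintro}

Theorem \ref{A} follows from Proposition \ref{B} by mapping a disc into $X$. For meromorphic functions one more step is needed, because a meromorphic solution of a Pell equation may have zeros and poles. On the closed disc we exclude poles by means of a Fermat curve. We then reduce modulo the maximal ideal and adapt Denef's argument in characteristic $p$.

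\begin{theointro}[Theorem \ref{field}]\label{Cintro}
For every $d\ge1$, Hilbert's tenth problem for the field $\Frac k\langle z_1,\dots,z_d\rangle$ with coefficients in $\Z[z_1]$ is unsolvable.
\end{theointro}

No predicate for the order at a point is used here. We do not treat the field of meromorphic functions on the open disc.

\subsection*{Notation and conventions}

From now on $k$ is any field which is complete for a non-trivial non-archimedean absolute value. We fix $\varpi\in k$ with $0<|\varpi|<1$, and we take $\varpi=p$ if $k$ has mixed characteristic $(0,p)$. The valuation $v$ is normalised by $v(\varpi)=1$. We write $k_0$ for the subfield of $k$ generated by $\varpi$, so that $k_0=\Q$ in mixed characteristic.

The letter $C$ denotes a complete algebraically closed extension of $k$, with residue field $\kappa$. We put $\D=\{\tau\in C:|\tau|\le1\}$ and $T=C\langle z\rangle$. The Gauss norm of $T$ is $\|\cdot\|$, and $\bar f\in\kappa[z]$ is the reduction of an element $f$ with $\|f\|\le1$.

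A \emph{system} is a finite set of polynomial equations. A coefficient in $\Z[\varpi,z]$ is given as an integer polynomial in $\varpi$ and $z$. A \emph{condition} on some variables is a system in these variables and in further unknowns. It holds in a ring if the further unknowns can be found in that ring. Invertibility and divisibility are conditions, and conditions are preserved by ring homomorphisms which respect the coefficients. In a domain, a disjunction of two conditions is again a condition: multiply each equation of the first by each equation of the second.

\section{Reminders on discs and annuli}

We collect the facts on analytic functions of one variable that we need. A general reference is \cite{BGR}.

\subsection{Gauss norms}\label{gauss}

By Weierstrass preparation, every non-zero element of $T$ is the product of a unit and of a polynomial whose roots lie in $\D$. In particular an element of $\Frac T$ without poles in $\D$ belongs to $T$.

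For $\tau\in\D$ and $0<\rho\le1$, put
\[\Bigl|\sum_j c_j(z-\tau)^j\Bigr|_{\tau,\rho}=\max_j|c_j|\rho^j.\]
This norm is multiplicative, so it extends to $\Frac T$. It equals $\|\cdot\|$ for $\rho=1$. For $f\neq0$ the function $\rho\mapsto|f|_{\tau,\rho}$ is continuous, and it is made of finitely many pieces of the form $|c|\rho^j$ with $c\in C^*$ and $j\in\Z$. It tends to infinity as $\rho\to0$ if $\tau$ is a pole of $f$.

If $\rho=|e|$ with $e\in C^*$, the residue field of $|\cdot|_{\tau,\rho}$ is $\kappa(t)$, where $t$ is the class of $(z-\tau)/e$. If moreover $|f|_{\tau,\rho}=1$, the order at $t=0$ of the class of $f$ is the exponent $j$ of the piece just to the left of $\rho$. These assertions are checked on units and on linear factors.

\subsection{Invertible functions}

The units of $T$ are the elements $u=c(1+h)$ with $c\in C^*$ and $\|h\|<1$ \cite[5.1.3]{BGR}. Hence $v(u(\tau))$ does not depend on $\tau\in\D$. We denote it by $v(u)$, and we obtain a homomorphism $v:T^*\to v(C^*)$.

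\begin{lem}\label{contraction}
Let $u\in T^*$. There is $\lambda<1$ such that, for every reduced $C$-affinoid algebra with its supremum norm and all $\xi,\xi'$ in its unit ball,
\[\|u(\xi)\|\le\|u\|,\qquad \|u(\xi)-u(\xi')\|\le\lambda\,\|u\|\,\|\xi-\xi'\|.\]
\end{lem}

\begin{proof}
Write $u=c(1+h)$ and take $\lambda=\|h\|$. It suffices to note that $\|\xi^j-\xi'^j\|\le\|\xi-\xi'\|$ for all $j$.
\end{proof}

For $r>0$ in $v(C^*)$, let $A_r$ be the algebra of the closed annulus $-r\le v(W)\le r$, with its supremum norm.

\begin{lem}\label{slope}
Let $u\in A_r^*$. There are $n\in\Z$ and $\gamma\in\mathbb{R}$ such that
\[v(u(w))=\gamma+n\,v(w)\]
for all $w\in C^*$ with $|v(w)|\le r$.
\end{lem}

\begin{proof}
For a non-zero $f=\sum_jc_jW^j$ in $A_r$ and $s\in[-r,r]$, put $\mu_f(s)=\min_j(v(c_j)+js)$. The function $\mu_f$ is concave and piecewise affine with integral slopes. We have $\mu_{fg}=\mu_f+\mu_g$ and $v(f(w))\ge\mu_f(v(w))$. Since $\mu_u=-\mu_{u^{-1}}$, the function $\mu_u$ is also convex, hence affine. Applying the inequality to $u$ and to $u^{-1}$ gives $v(u(w))=\mu_u(v(w))$.
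\end{proof}

\subsection{Discs in a rigid space}\label{discs}

In this paragraph $C$ is the completion of an algebraic closure of $k$. Let $X$ be a rigid space over $k$. We call $f\in\Of(X)$ \emph{non-degenerate} if, for some affinoid open $U\subset X$, the form $df$ is non-zero at some smooth point of the reduced space $(U_C)_{\rm red}$.

In characteristic $0$, a function which is not locally constant on $X(C)$ is non-degenerate. Indeed, if $df$ vanishes on the smooth locus of $(U_C)_{\rm red}$, then $f$ is constant on each irreducible component. In any characteristic, an affinoid of positive dimension has a non-degenerate function, namely one of the coordinates of a closed immersion into a polydisc. The same holds for a Stein space of positive dimension, because its global functions are dense in the algebras of an exhaustion by affinoids.

\begin{lem}\label{section}
Let $f\in\Of(X)$ be non-degenerate. There are a polynomial $Q\in k[Z]$ and a homomorphism of $k$-algebras $\Of(X)\to T$ which sends $Q(f)$ to $z$. If $k\subset\C_p$, one can take $Q\in\Q[Z]$.
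\end{lem}

\begin{proof}
By the implicit function theorem, the map $f:(U_C)_{\rm red}\to\mathbb{A}^1_C$ has an analytic section $\sigma$ over some disc $\Delta$ of positive radius. The separable closure of $k$ is dense in $C$, so $\Delta$ contains a simple root $\alpha$ of a polynomial $Q_0\in k[Z]$. If $k\subset\C_p$ we can take $Q_0\in\Q[Z]$, because the algebraic numbers are dense in $\C_p$.

Since $Q_0'(\alpha)\ne0$, for $N$ large there is an analytic map $\theta$ from the closed unit disc to $\Delta$ with $Q_0(\theta(z))=\varpi^Nz$. Put $Q=\varpi^{-N}Q_0$. Pulling back along $\sigma\circ\theta$ gives the homomorphism.
\end{proof}

\section{Pell equations and slopes}

\subsection{Statement of the main result}

\begin{theo}\label{main}
To each $P\in\Z[N_1,\dots,N_r]$ one can effectively attach a system $\Sigma_P$ over $\Z[\varpi,z]$ such that the following are equivalent:
\begin{enumerate}
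\item[(i)] $P$ has a zero in $\Z^r$;
\item[(ii)] $\Sigma_P$ has a solution in $k_0[z]$;
\item[(iii)] $\Sigma_P$ has a solution in $T=C\langle z\rangle$.
\end{enumerate}
\end{theo}

The system is built from the equation
\begin{equation}\label{pell}
a\,(x^2+y^2-1)+zxy=0,
\end{equation}
in which $a$ is an invertible unknown. Formally it says that $x+yW$ has norm $1$, where $z=a(W+W^{-1})$. To evaluate $x+yW$ at $W=\beta$, we reduce $x+\beta y$ modulo
\[m_a(\beta)=a(\beta^2+1)-z\beta .\]
We first describe some polynomial solutions, which will give (i)$\Rightarrow$(ii). We then show that every analytic solution has the same valuations as one of these, up to an additive constant. This will give (iii)$\Rightarrow$(i).

\subsection{Polynomial solutions}\label{poly}

Put $S=W+W^{-1}$. The ring $\Z[W,W^{-1}]$ is free over $\Z[S]$ with basis $1,W$. For $n\in\Z$, define $x_n,y_n\in\Z[S]$ by
\[W^n=x_n(S)+y_n(S)\,W.\]
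Replacing $W$ by $W^{-1}$ and multiplying the two identities, we get
\begin{equation}\label{norm}
x_n^2+Sx_ny_n+y_n^2=1.
\end{equation}

\begin{lem}\label{witness}
Let $a\in k_0^*$ and $n\in\Z$. The polynomials $x=x_n(z/a)$ and $y=y_n(z/a)$ satisfy \eqref{pell}, and for every $\beta\in k_0^*$ we have
\[x+\beta y\equiv\beta^n\pmod{m_a(\beta)}\quad\text{in }k_0[z].\]
\end{lem}

\begin{proof}
The first assertion is \eqref{norm}. The polynomial $m_a(\beta)$ has degree one in $z$, with root $a(\beta+\beta^{-1})$. The value of $x+\beta y$ at this root is $\beta^n$, by the definition of $x_n$ and $y_n$.
\end{proof}

\subsection{Analytic solutions}

Our equations require $a$ and $\beta$ to be invertible, but not to be constant. The next proposition shows that this is enough.

\begin{prop}\label{key}
Let $a\in T^*$ with $r=v(a)>0$, and let $x,y\in T$ satisfy \eqref{pell}. There are $n\in\Z$ and $\gamma\in\mathbb{R}$ with the following property. If $\beta,c\in T^*$ satisfy
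\[|v(\beta)|\le r\qquad\text{and}\qquad x+\beta y\equiv c\pmod{m_a(\beta)},\]
then $v(c)=\gamma+n\,v(\beta)$.
\end{prop}

\begin{proof}
We first solve $z=a(z)(W+W^{-1})$ for $z$ on the annulus. In $A_r$ we have $\|W+W^{-1}\|\le|\varpi|^{-r}=\|a\|^{-1}$. By Lemma \ref{contraction}, the map
\[\xi\longmapsto a(\xi)\,(W+W^{-1})\]
sends the unit ball of $A_r$ to itself and is a strict contraction. Let $\zeta\in A_r$ be its fixed point. Substituting $\zeta$ for $z$ in \eqref{pell} and dividing by the unit $a(\zeta)$, we obtain
\[\bigl(x(\zeta)+y(\zeta)W\bigr)\bigl(x(\zeta)+y(\zeta)W^{-1}\bigr)=1 .\]
So $u=x(\zeta)+y(\zeta)W$ is a unit of $A_r$. Let $n$ and $\gamma$ be attached to $u$ by Lemma \ref{slope}.

Now let $\beta$ and $c$ be as in the statement. The units $a\beta$ and $a\beta^{-1}$ have norm at most $1$. By Lemma \ref{contraction} their sum is a strict contraction of $\D$, so it has a fixed point $\tau$. Put $w=\beta(\tau)$. Then $v(w)=v(\beta)$, so $w$ lies in the annulus, and
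\begin{equation}\label{fixed}
\tau=a(\tau)\,(w+w^{-1}).
\end{equation}
The map $\xi\mapsto a(\xi)(w+w^{-1})$ is also a strict contraction of $\D$. It fixes $\tau$ by \eqref{fixed}, and it fixes $\zeta(w)$ by the definition of $\zeta$. Hence $\zeta(w)=\tau$.

By \eqref{fixed} again, $m_a(\beta)$ vanishes at $\tau$. The congruence therefore gives
\[c(\tau)=x(\tau)+w\,y(\tau)=u(w).\]
Taking valuations, we find $v(c)=\gamma+n\,v(\beta)$.
\end{proof}

\section{Multiplication and end of the proof}

\subsection{Integers and their products}

We represent an integer $n$ by a unit of valuation $n$. Let $\Exp(a,b,c,d)$ be the following condition: $a,b,c,d$ are invertible, and there is a solution $(x,y)$ of \eqref{pell} such that
\begin{align*}
x+y&\equiv1\pmod{m_a(1)},\\
x+\varpi y&\equiv c\pmod{m_a(\varpi)},\\
x+by&\equiv d\pmod{m_a(b)}.
\end{align*}

\begin{lem}\label{exp}\leavevmode
\begin{enumerate}
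\item[(1)] For $a,b\in k_0^*$ and $n\in\Z$, the condition $\Exp(a,b,\varpi^n,b^n)$ holds in $k_0[z]$.
\item[(2)] If $\Exp(a,b,c,d)$ holds in $T$ and $v(a)\ge\max(1,|v(b)|)$, then $v(c)\in\Z$ and $v(d)=v(b)\,v(c)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Lemma \ref{witness}. For (2), apply Proposition \ref{key} with $\beta=1$, $\beta=\varpi$ and $\beta=b$. The three congruences give in turn $\gamma=0$, $v(c)=n$ and $v(d)=n\,v(b)$.
\end{proof}

It remains to impose the inequality of (2) by equations. We define two conditions:
\begin{align*}
\Int(c)&:\quad \Exp(\varpi,1,c,1);\\
\Mul(b,c,d)&:\quad \Int(b),\text{ and there is $a$ with }
a\,(b^2+\varpi b^4+\varpi)=\varpi^2b^2\text{ and }\Exp(a,b,c,d).
\end{align*}

\begin{prop}\label{mul}\leavevmode
\begin{enumerate}
\item[(1)] For $m,n\in\Z$, the conditions $\Int(\varpi^n)$ and $\Mul(\varpi^m,\varpi^n,\varpi^{mn})$ hold in $k_0[z]$.
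\item[(2)] If $\Int(c)$ holds in $T$, then $v(c)\in\Z$. If $\Mul(b,c,d)$ holds in $T$, then $v(d)=v(b)\,v(c)$.
\end{enumerate}
\end{prop}

\begin{proof}
The assertions on $\Int$ are the case $a=\varpi$, $b=1$ of Lemma \ref{exp}.

Let $\beta\in C^*$ have integral valuation $m$. The terms of $1+\varpi\beta^2+\varpi\beta^{-2}$ have valuations $0$, $1+2m$ and $1-2m$, and the least of these occurs only once. So the sum is non-zero, and
\begin{equation}\label{length}
v\Bigl(\frac{\varpi^2}{1+\varpi\beta^2+\varpi\beta^{-2}}\Bigr)=
\begin{cases}2&\text{if }m=0,\\ 2|m|+1&\text{if }m\ne0.\end{cases}
\end{equation}
For (1), take $\beta=\varpi^m$, let $a\in k_0^*$ be the fraction in \eqref{length}, and apply Lemma \ref{exp}(1).

For (2), suppose that $\Mul(b,c,d)$ holds in $T$. Then $v(b)\in\Z$, and $a(0)$ is the fraction in \eqref{length} for $\beta=b(0)$. Thus $v(a)\ge\max(1,|v(b)|)$, and Lemma \ref{exp}(2) applies.
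\end{proof}

\subsection{Proof of Theorem \ref{main}}

By introducing new variables, one rewrites $P=0$ effectively as a finite list of relations of the forms
\[N_i=1,\qquad N_i+N_j=N_l,\qquad N_iN_j=N_l,\]
which is solvable in $\Z$ if and only if $P=0$ is. For each variable $N_i$ take an unknown $c_i$. The system $\Sigma_P$ consists of all the conditions $\Int(c_i)$ and, for each relation in the list, of the corresponding condition
\[c_i=\varpi,\qquad c_ic_j=c_l,\qquad \Mul(c_i,c_j,c_l).\]

If $(n_i)_i$ is an integral solution of the list, then $c_i=\varpi^{n_i}$ extends to a solution of $\Sigma_P$ in $k_0[z]$, by Proposition \ref{mul}(1). This proves (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is clear. Suppose finally that $\Sigma_P$ has a solution in $T$. By Proposition \ref{mul}(2), the $c_i$ are units whose valuations are integers, and these integers satisfy every relation in the list. This proves (iii)$\Rightarrow$(i).\qed

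\subsection{Proof of Theorem \ref{A}}

\begin{coro}\label{general}
Let $X$ be a rigid space over $k$, let $f\in\Of(X)$ be non-degenerate, and let $Q$ be as in Lemma \ref{section}. For every ring $R$ with $k_0[Q(f)]\subset R\subset\Of(X)$, Hilbert's tenth problem for $R$ with coefficients in $\Z[\varpi,Q(f)]$ is unsolvable.
\end{coro}

\begin{proof}
We have homomorphisms $k_0[z]\to R\to T$, the first of which sends $z$ to $Q(f)$, and their composite is the inclusion. Substitute $Q(f)$ for $z$ in $\Sigma_P$. By Theorem \ref{main}, the resulting system has a solution in $R$ if and only if $P$ has an integral zero. The latter is undecidable \cite{Ma}.
\end{proof}

In the situation of Theorem \ref{A}, the given function $f$ is non-degenerate by \S\ref{discs}. We have $\varpi=p$ and $k_0=\Q$, and we can take $Q\in\Q[Z]$. Since $R$ contains $\Q$, clearing denominators turns a system over $\Z[Q(f)]$ into an equivalent system over $\Z[f]$. Theorem \ref{A} follows.\qed

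\begin{rem}
The argument also applies to the Robba ring over $k\subset\C_p$ in a variable $Z$, with coefficients in $\Z[t]$ where $t=\log(1+Z)$. Substitute $t/p^2$ for $z$ in $\Sigma_P$. A solution in the Robba ring converges on some annulus $\rho<|Z|<1$. Choose a root of unity $\eta$ of $p$-power order with $|\eta-1|>\max(\rho,|p|^2)$. The map $z\mapsto\eta\exp(p^2z)-1$ sends the closed unit disc into this annulus, and it pulls $t/p^2$ back to $z$. So $P$ has an integral zero. The converse follows from Theorem \ref{main}(ii).
\end{rem}

\section{Meromorphic functions on the closed disc}

\subsection{Statement of the result}

\begin{theo}\label{field}
Let $F$ be a field with $k\langle z\rangle\subset F\subset\Frac T$. Then Hilbert's tenth problem for $F$ with coefficients in $\Z[\varpi,z]$ is unsolvable.
\end{theo}

This contains Theorem \ref{Cintro}. Indeed, take $z=z_1$, and let $C$ be a complete algebraically closed extension of $\Frac k\langle z_2,\dots,z_d\rangle$, equipped with the Gauss norm.

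In this section $p\ge0$ is the characteristic of $\kappa$. When $p>0$ we write $m\mid^pn$ if $n=\pm p^em$ for some $e\ge0$, and we use the following result.

\begin{theo}[Denef \cite{De79}]\label{denef}
Let $p$ be a prime. No algorithm decides whether a positive existential sentence is true in the structure $(\Z;0,1,+,\mid,\mid^p)$.
\end{theo}

The encoding of this structure by Pell equations in \S\ref{end} follows Denef. The additional work is to make sure that all the unknowns can be reduced to $\kappa[z]$.

\subsection{Excluding poles}

Fix a prime $\ell\ge3$ different from $p$. Let $\Sm(f)$ be the condition that $1+f^\ell$ and $1+zf^\ell$ are both $\ell$-th powers. The second requirement is modelled on Julia Robinson's definition of $\Z_p$ in $\Q_p$ \cite{Ro}. The first uses the principle behind Berkovich's form of Picard's theorem \cite[\S4.5]{Be}.

\begin{lem}\label{small}
If $f\in k\langle z\rangle$ and $\|f\|<1$, then $\Sm(f)$ holds in $k\langle z\rangle$. Conversely, if $\Sm(f)$ holds in $\Frac T$, then $f\in T$ and $\|f\|<1$.
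\end{lem}

\begin{proof}
The binomial series of exponent $1/\ell$ has coefficients in $\Z[1/\ell]$, and $|\ell|=1$. This proves the first assertion.

Suppose that $g^\ell=1+f^\ell$ and $h^\ell=1+zf^\ell$ in $\Frac T$. If $\|f\|>1$, then $(h/f)^\ell$ reduces to $z$, which is not an $\ell$-th power in $\kappa(z)$. So $\|f\|\le1$.

Assume that $f$ has a pole $\tau\in\D$. By \S\ref{gauss} there is a smallest $\rho\in(0,1]$ with $|f|_{\tau,\rho}=1$. The piece just to the left of $\rho$ has an exponent $j<0$. Since $|C^*|$ is divisible, we get $\rho\in|C^*|$. The class of $f$ in the residue field $\kappa(t)$ of $|\cdot|_{\tau,\rho}$ then has a pole at $t=0$. As $|g|_{\tau,\rho}\le1$, the classes of $f$ and $g$ define a non-constant rational map from the line to the Fermat curve of degree $\ell$ over $\kappa$. This curve is smooth of positive genus, so this contradicts L\"uroth's theorem. Hence $f\in T$.

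The same argument with the Fermat curve, applied to the Gauss norm, shows that $\bar f$ is constant. Finally $1+\bar f^{\,\ell}z$ is an $\ell$-th power in $\kappa(z)$, which forces $\bar f=0$.
\end{proof}

We write $\An(f)$ for $\Sm(\varpi f)$. This condition holds in $k\langle z\rangle$ for every $f\in\Z[z]$. If it holds in $\Frac T$, then $f\in T$.

\subsection{Reduction of Pell equations}

Let $\Pell(s;x,y)$ be the condition that there is $h$ with
\[\An(x),\quad\An(y),\quad\An(h),\qquad x^2+sxy+y^2=1,\qquad x+y-1=(s-2)h.\]
If $s\in\Z[z]$, then $\Pell(s;x_n(s),y_n(s))$ holds in $k\langle z\rangle$ for every $n$, because $x_n(2)+y_n(2)=1$.

\begin{lem}\label{reduction}
Let $s\in T$ with $\|s\|\le1$ and $\bar s$ non-constant. If $\Pell(s;x,y)$ holds in $\Frac T$, then $x$ and $y$ lie in the unit ball of $T$, and $(\bar x,\bar y)=(x_n(\bar s),y_n(\bar s))$ for a unique $n\in\Z$.
\end{lem}

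\begin{proof}
We have $x,y,h\in T$ by Lemma \ref{small}. The polynomial $W^2-\bar sW+1$ has no root in $\kappa(z)$. Indeed, a root would be a unit of $\kappa[z]$, and $\bar s$ would be constant. So the quadratic form $X^2+\bar sXY+Y^2$ is anisotropic over $\kappa(z)$. If $\max(\|x\|,\|y\|)>1$, rescaling and reducing the Pell equation would give a non-trivial zero of this form. Hence $\|x\|,\|y\|\le1$. Since $\|s-2\|=1$, we also have $\|h\|\le1$.

Put $\delta=\deg\bar s$. By Hensel's lemma, the equation $\theta^2-\theta+\bar s^{-2}=0$ has a root $\theta\equiv1$ in $\kappa[[1/z]]$. Then $\omega=\bar s\theta$ is a root of $W^2-\bar sW+1$ in $\kappa((1/z))$, of degree $\delta$. Choose $n$ such that $u=(\bar x+\bar y\omega)\omega^{-n}$ satisfies $|\deg u|\le\delta/2$, and write $u=x'+y'\omega$ with $x',y'\in\kappa[z]$. As $u$ has norm $1$ over $\kappa(z)$,
\[y'(\omega-\omega^{-1})=u-u^{-1}.\]
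The right side has degree at most $\delta/2$, so $y'=0$ and $u=\pm1$. Thus $(\bar x,\bar y)=\pm(x_n(\bar s),y_n(\bar s))$. Evaluating $\bar x+\bar y$ at a root of $\bar s-2$ shows that the sign equals $1$ in $\kappa$. The integer $n$ is unique because $\omega$ has infinite order.
\end{proof}

We will use some identities which follow at once from \S\ref{poly}. Put $d_n=2x_n+Sy_n$. Then
\[d_n=W^n+W^{-n},\qquad y_n=\frac{W^n-W^{-n}}{W-W^{-1}}.\]
Hence $y_n(2)=n$, $d_{mn}=d_n(d_m)$ and $y_{mn}=y_m\cdot y_n(d_m)$. We have $d_0=2$. For $n\ne0$ the polynomial $d_n$ is monic of degree $|n|$ and has no term of degree $|n|-1$. If $p>0$, then $d_{pn}\equiv d_n^{\,p}\pmod p$.

\subsection{Proof of Theorem \ref{field}}\label{end}

Call a pair $(x,y)$ satisfying $\Pell(z;x,y)$ a \emph{code}. The integer given by Lemma \ref{reduction} is its \emph{index}. The \emph{standard code} of $n$ is $(x_n(z),y_n(z))$.

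Suppose first that $p=0$, and let $P\in\Z[N_1,\dots,N_r]$. Ask for codes $(X_i,Y_i)$ and an element $h$ such that $\An(h)$ holds and
\[P(Y_1,\dots,Y_r)=(z-2)h.\]
The standard codes of an integral zero of $P$ give a solution in $k\langle z\rangle$. Conversely, take a solution in $\Frac T$, with indices $n_i$. Evaluating at $z=2$ and reducing gives $P(n_1,\dots,n_r)=0$ in $\kappa$, hence in $\Z$. The theorem follows from \cite{Ma}.

Suppose now that $p>0$. We say that a relation $\mathcal R\subset\Z^r$ is \emph{encoded} if there is a condition on $r$ codes with the following two properties:
\begin{itemize}
\item it holds in $k\langle z\rangle$ for the standard codes of every element of $\mathcal R$;
\item whenever it holds in $\Frac T$, the tuple of indices lies in $\mathcal R$.
\end{itemize}
Encoded relations are effectively closed under conjunction, disjunction and existential quantification. An encoded sentence is true if and only if its condition holds in $F$. By Theorem \ref{denef}, it suffices to encode the basic relations of $(\Z;0,1,+,\mid,\mid^p)$.

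Equality is encoded by equality of codes, and the constants $0$ and $1$ by the pairs $(1,0)$ and $(0,1)$. Addition is encoded by the product
\[(x,y)\cdot(x',y')=(xx'-yy',\ xy'+x'y+zyy'),\]
which is the multiplication of $x+yW$ by $x'+y'W$. In particular the set $\Z\setminus p\Z$ is encoded.

\begin{lem}\label{relations}
Let $\mathcal N\subset\Z\setminus\{0\}$ be encoded. Then the following relations in $(m,n)$ are encoded:
\begin{enumerate}
\item[(1)] $m\in\mathcal N$ and $m\mid n$;
\item[(2)] $m\in\mathcal N$ and $m\mid^pn$.
\end{enumerate}
\end{lem}

Granting the lemma, take first $\mathcal N=\Z\setminus p\Z$ in (2) and quantify over $m$. This shows that $\Z\setminus\{0\}$ is encoded. Next take $\mathcal N=\Z\setminus\{0\}$, and add the case $m=n=0$ by a disjunction. This encodes $\mid$ and $\mid^p$, and proves the theorem.

\begin{proof}[Proof of Lemma \ref{relations}]
Let $(x,y)$ and $(x',y')$ be codes, of indices $m$ and $n$. In both cases we impose on $(x,y)$ the condition which encodes $\mathcal N$. So we may assume that $m\ne0$.

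(1) Ask for $h$ with $\An(h)$ and $y'=hy$. For the standard codes of $m$ and $n=mj$, the polynomial $h=y_j(d_m(z))$ is a solution. Conversely, take a solution in $\Frac T$. Since $m\ne0$ we have $\|y\|=1$, and so $h$ lies in the unit ball of $T$. Hence $y_m$ divides $y_n$ in $\kappa[z]$. It follows that $W^{2m}-1$ divides $W^{2n}-1$ in $\kappa[W,W^{-1}]$. The class of $W$ modulo $W^{2m}-1$ has order $2|m|$, so $m\mid n$.

(2) Put $s=2x+zy$ and $s'=2x'+zy'$. Ask for $X,Y,X',Y'$ such that
\begin{gather*}
\Pell(s;X,Y),\qquad\Pell(s+1;X',Y'),\\
s'=2X+sY,\qquad\Sm\bigl(2X'+(s+1)Y'-s'-1\bigr).
\end{gather*}
Consider the standard codes of $m$ and $n=\pm qm$, where $q$ is a power of $p$. Take $(X,Y)=(x_q(s),y_q(s))$ and $(X',Y')=(x_q(s+1),y_q(s+1))$. We have $s'=d_q(s)$. Moreover $d_q(s+1)-d_q(s)-1$ lies in $p\Z[z]$, because $d_q\equiv S^q\pmod p$. So the condition holds in $k\langle z\rangle$, by Lemma \ref{small}.

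Conversely, take a solution in $\Frac T$. The polynomial $\bar s=d_m(z)$ is non-constant. By Lemmas \ref{small} and \ref{reduction} there are $j,j'\ge0$ with
\[d_n(z)=d_j(\bar s),\qquad d_n(z)+1=d_{j'}(\bar s+1).\]
Since $\bar s$ is transcendental over $\kappa$, we get $d_j(S)+1=d_{j'}(S+1)$ in $\kappa[S]$. Comparing degrees gives $j=j'$, and $j=0$ is impossible. Write $j=p^ei$ with $i$ prime to $p$. Taking $p^e$-th roots, we obtain
\[d_i(S)+1=d_i(S+1).\]
If $i\ge2$, the coefficient of $S^{i-1}$ is $0$ on the left and $i\ne0$ on the right. So $i=1$. Then $d_n=d_{p^em}$ in $\kappa[z]$, and comparing degrees gives $n=\pm p^em$.
\end{proof}

\begin{rem}
When $k$ has equal characteristic, this argument removes $\varpi$ from the coefficients in Corollary \ref{general}. For a ring which maps to $T$, the conditions $\An$ can be omitted. The only other occurrence of $\Sm$ can be replaced by an equation, since $p=0$ in $k$. The resulting systems have coefficients in $\Z[z]$, and they are solvable in $T$ if and only if they are solvable in the image of $\Z[z]$. So over any complete non-trivially valued non-archimedean field, an affinoid or Stein space $X$ of positive dimension carries a function $f$ such that Hilbert's tenth problem for $\Of(X)$ with coefficients in $\Z[f]$ is unsolvable.
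\end{rem}

\begin{thebibliography}{BGR84}

\bibitem[Art68]{Ar} M. Artin, On the solutions of analytic equations, \emph{Invent. Math.} 5 (1968), 277--291.

\bibitem[AK66]{AK} J. Ax and S. Kochen, Diophantine problems over local fields III. Decidable fields, \emph{Ann. of Math.} 83 (1966), 437--456.

\bibitem[Ber90]{Be} V. G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys and Monographs 33, Amer. Math. Soc., 1990.

\bibitem[BGR84]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Grundlehren Math. Wiss. 261, Springer, 1984.

\bibitem[Den78]{De78} J. Denef, The Diophantine problem for polynomial rings and fields of rational functions, \emph{Trans. Amer. Math. Soc.} 242 (1978), 391--399.

\bibitem[Den79]{De79} J. Denef, The Diophantine problem for polynomial rings of positive characteristic, in \emph{Logic Colloquium '78}, North-Holland, 1979, 131--145.

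\bibitem[GP15]{GP} N. Garcia-Fritz and H. Pasten, Uniform positive existential interpretation of the integers in rings of entire functions of positive characteristic, \emph{J. Number Theory} 156 (2015), 368--393.

\bibitem[LP95]{LP} L. Lipshitz and T. Pheidas, An analogue of Hilbert's tenth problem for $p$-adic entire functions, \emph{J. Symbolic Logic} 60 (1995), 1301--1309.

\bibitem[Mat70]{Ma} Yu. V. Matiyasevich, Enumerable sets are Diophantine, \emph{Dokl. Akad. Nauk SSSR} 191 (1970), 279--282.

\bibitem[Phe91]{Ph} T. Pheidas, Hilbert's tenth problem for fields of rational functions over finite fields, \emph{Invent. Math.} 103 (1991), 1--8.

\bibitem[PZ00]{PZ} T. Pheidas and K. Zahidi, Undecidability of existential theories of rings and fields: a survey, in \emph{Hilbert's tenth problem: relations with arithmetic and algebraic geometry}, Contemp. Math. 270, Amer. Math. Soc., 2000, 49--105.

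\bibitem[Rob65]{Ro} J. Robinson, The decision problem for fields, in \emph{The theory of models}, North-Holland, 1965, 299--311.

\bibitem[Vid03]{Vi} X. Vidaux, An analogue of Hilbert's tenth problem for fields of meromorphic functions over non-Archimedean valued fields, \emph{J. Number Theory} 101 (2003), 48--73.

\end{thebibliography}

\end{document}
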